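\documentclass{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbO}{\mathbb{O}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hg}{\mathsf{h}}
\newcommand{\dec}{\mathsf{dec}}
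\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\md}{mid}

\begin{document}
\title[Strong linkage for finite classical groups]{A strong linkage principle and Craven's conjecture for finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a strong linkage principle for the unipotent $\ell$-blocks of the finite unitary groups, and of the finite symplectic and orthogonal groups over fields of odd order. It holds at every odd unitary prime $\ell$ and in every weight. We deduce, for these groups and all odd non-defining primes, Craven's conjecture that the unipotent decomposition matrix is unitriangular with respect to the perversity function.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a finite group of Lie type over $\bbF_q$ and let $\ell$ be a prime not dividing $q$. Two general theorems limit the simple modules that can occur in the $\ell$-reduction of a unipotent character. One is the classification of blocks \cite{FS82,FS89,CE94}. The other is the unitriangularity of the decomposition matrix for the order on families \cite{Ge91,BDT20}, an order which does not depend on $\ell$. For $\mathrm{GL}_n(q)$ both are subsumed by the strong linkage principle, familiar from algebraic groups \cite{An80} and available here through the $q$-Schur algebra and its Jantzen sum formula \cite{DJ89,JM97}. No such principle is known for the other types in general, although their decomposition matrices contain many zeros that the two theorems do not explain. Some of these zeros are predicted by a conjecture of Craven \cite{Cr11,Cr12}. Let $d$ be the order of $q$ modulo $\ell$ and let $\kappa\geq 1$ be prime to $d$. Craven extracts a number $\pi_{\kappa/d}(\chi)$ from the generic degree of a unipotent character $\chi$, and expects the decomposition matrix to be unitriangular with respect to it. He treated blocks of cyclic defect. Dudas and Malle \cite[Conj.~8.1]{DM20} tested the conjecture in small rank and listed undetermined entries of their tables whose vanishing depends on it.

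\smallskip

This paper deals with the classical groups and with odd primes $\ell$. Their unipotent characters are labeled by partitions or symbols, and their blocks are obtained by removing hooks or co-hooks of a length $e$ determined by $d$. What is known depends on the kind of prime:
\begin{itemize}
\item \emph{(linear primes)} the decomposition numbers are controlled by $q$-Schur algebras, by the work of Gruber and Hiss \cite{GH97};
\item \emph{(unitary primes)} no such description is available. In unbounded rank, the Brauer trees were found by Fong and Srinivasan \cite{FS90}. Dudas and Norton treated the principal blocks of weight $2$ of $\mathrm{Sp}_{4e}(q)$ and $\mathrm{SO}_{4e+1}(q)$ in \cite{DN21}, and the entries inside certain Harish-Chandra series in \cite{DN23}.
\end{itemize}
Our result applies to all unipotent blocks and to all pairs of Harish-Chandra series. To state it, draw a label on an abacus. For a symbol the abacus has the two rows of the symbol, and for a unitary group its two rows consist of the even and the odd $\beta$-numbers. Remove hooks (or co-hooks) until the core is reached, and record each time the position where the bead lands. We call these the \emph{hook positions} of the label. We write $d_{\chi,\psi}$ for the multiplicity, in the $\ell$-reduction of $\chi$, of the simple module attached to $\psi$ by unitriangularity.

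\smallskip
\noindent\textbf{Main Theorem.} (Theorems \ref{thm:linkage} and \ref{thm:craven})
\emph{Let $G$ be $\mathrm{GL}_n(q)$ or $\mathrm{GU}_n(q)$, or one of $\mathrm{Sp}_{2n}(q)$, $\mathrm{SO}_{2n+1}(q)$, $\mathrm{O}^\pm_{2n}(q)$ with $q$ odd. Let $\ell\nmid q$ be an odd prime, and let $\chi\neq\psi$ be unipotent characters of $G$ with $d_{\chi,\psi}\neq 0$.
\begin{enumerate}
\item[(a)] (Strong linkage.) If $d>1$, the hook positions of $\chi$ can be matched with those of $\psi$ so that each is at most as high as its partner. Partners in different rows differ in height by at least $e$, and occur only when $\ell$ is unitary.
\item[(b)] (Craven's conjecture.) We have $\pi_{\kappa/d}(\chi)>\pi_{\kappa/d}(\psi)$ for every $\kappa\geq1$ prime to $d$. The same is true for $\mathrm{SO}_{2n}^\pm(q)$ with $q$ odd.
\end{enumerate}}

\smallskip

The prime $\ell$ is not assumed to be large. In particular the theorem covers blocks with non-abelian defect groups, which lie outside the scope of the perverse equivalences that motivated Craven. Part (a) forces zeros which neither (b) nor the order on families detects, see Example~\ref{ex:DN}. For $\mathrm{GL}_n(q)$ the order in (a) is the product order of Fayers and Tan \cite{FT06,Ta09}, and (a) is known. At linear primes it is essentially a consequence of \cite{GH97}. We include these cases because they are needed for (b). At unitary primes we know of no earlier form of (a), proved or conjectured. We do not treat the exceptional groups, nor the symplectic and orthogonal groups in characteristic~$2$.

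\smallskip

The key idea is taken from Dudas and Norton \cite[\S2.3]{DN21}. To show that certain decomposition numbers vanish, they induce to a larger group, where the order on families rules out more than it did before. They do this for three projective modules, with sequences of $i$-induction functors chosen by hand. Our proof turns this into a general method, in three stages:
\begin{itemize}
\item[(1)] We show that a non-zero decomposition number survives the Harish-Chandra induction which pushes down the lowest holes of the abacus of $\psi$;
\item[(2)] We push these holes into one well-chosen residue class. The order on families in the larger group then gives an inequality between numbers of hook positions, and Hall's marriage theorem assembles these inequalities into (a);
\item[(3)] We express $\pi_{\kappa/d}$ as a sum over pairs of holes, and deduce (b) from (a) by convexity.
\end{itemize}

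\section{Representation theory for the classical types}

Throughout, $\ell$ is an odd prime not dividing $q$, $d$ is the order of $q$ in $\bbF_\ell^\times$, and $\bbN=\{0,1,2,\ldots\}$. We fix one of the following families of groups $G_n$, with $q$ odd in types $BC$ and $D$. To it we attach a subgroup $P$ of $\bbZ\times\bbZ/2$ and an integer $\delta$.
$$\begin{array}{c|c|c|c}
\text{type} & G_n & P & \delta\\\hline
A & \mathrm{GL}_n(q) & \bbZ\times\{0\} & 1\\
{}^2\!A & \mathrm{GU}_n(q) & \{(x,x \bmod 2)\mid x\in\bbZ\} & 2\\
BC & \mathrm{SO}_{2n+1}(q)\text{ or }\mathrm{Sp}_{2n}(q) & \bbZ\times\bbZ/2 & 1\\
D & \mathrm{O}^+_{2n}(q)\text{ or }\mathrm{O}^-_{2n}(q) & \bbZ\times\bbZ/2 & 1
\end{array}$$

\subsection{Combinatorics}

\subsubsection{Partitions and symbols}\label{sssec:labels}
An element $z=(x,\epsilon)$ of $P$ is a \emph{position}, of \emph{height} $\hg(z):=x$, lying in the \emph{row} $P_\epsilon:=P\cap(\bbZ\times\{\epsilon\})$. Set $u:=(\delta,0)$, so that each non-empty row is a coset of $\bbZ u$. An \emph{abacus} is a subset $\Lambda\subset P$ containing all positions of sufficiently small height and no position of sufficiently large height. Its elements are its \emph{beads}, and the other positions are its \emph{holes}.

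\smallskip

For a partition $\lambda$ and $s\in\bbZ$ let $\beta_s(\lambda):=\{\lambda_i+s-i+1\mid i\geq1\}$, the $\beta$-set of charge $s$. The \emph{labels} of $G_n$ are the following abaci.
\begin{itemize}
\item In types $A$ and ${}^2\!A$, the sets $\{z\in P\mid \hg(z)\in\beta_0(\lambda)\}$ with $|\lambda|=n$.
\item In type $BC$, the sets $\beta_t(\lambda^1)\times\{0\}\cup\beta_{-1-t}(\lambda^2)\times\{1\}$ with $t\in2\bbZ$ and $|\lambda^1|+|\lambda^2|+t^2+t=n$. These are the symbols of \cite{DN21}.
\item In type $D$, the sets $\beta_t(\lambda^1)\times\{0\}\cup\beta_{-t}(\lambda^2)\times\{1\}$ with $|\lambda^1|+|\lambda^2|+t^2=n$, where $t\in\bbZ$ is even for $\mathrm{O}^+_{2n}(q)$ and odd for $\mathrm{O}^-_{2n}(q)$.
\end{itemize}
In the last two cases we put $t(\Lambda):=t$, and we write $\Lambda^\dag:=\Lambda+(0,1)$ for the abacus with its rows exchanged.

\smallskip

Let $\one_Z$ be the characteristic function of a set $Z$. For abaci $\Lambda,\Theta$ and a function $f:P\to\bbR$, consider the finite sum
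$$\Delta_f(\Lambda,\Theta):=\sum_{z\in P}f(z)\big(\one_\Theta(z)-\one_\Lambda(z)\big).$$
It should be read as the sum of $f$ over the holes of $\Lambda$ minus its sum over the holes of $\Theta$. Clearly $\Delta_f(\Lambda,\Xi)=\Delta_f(\Lambda,\Theta)+\Delta_f(\Theta,\Xi)$. Relative to $\beta_0(\varnothing)$, the set $\beta_s(\lambda)$ has $s$ more elements, and their sum is larger by $|\lambda|+s(s+1)/2$. Hence
\begin{equation}\label{eq:rank}
\Delta_1(\Lambda,\Theta)=\Delta_{\hg}(\Lambda,\Theta)=0\quad\text{if $\Lambda,\Theta$ are labels of the same group.}
\end{equation}

\subsubsection{Hooks and cores}
For $z=(x,\epsilon)$ put $q^z:=(-1)^\epsilon q^x$. The \emph{residue} of $z$ is the image of $q^z$ in $\bbF_\ell^\times$. The positions of residue $1$ form a subgroup of finite index in $P$ not containing $(0,1)$. This subgroup therefore has a unique generator $v$ of positive height, and we set $e:=\hg(v)$. In type ${}^2\!A$ the integer $e$ is the order of $-q$ modulo $\ell$. In types $BC$ and $D$ with $d$ even we have $v=(d/2,1)$. In the remaining cases $v=(d,0)$. The prime $\ell$ is \emph{linear} if $v\in\bbZ u$, and \emph{unitary} otherwise. A function on $P$ is \emph{periodic} if it is invariant under translation by $v$.

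\smallskip

If $z$ is a hole of $\Lambda$ and $z+v$ is a bead, \emph{removing the hook at $z$} means moving that bead to $z$. For symbols at unitary primes this is the removal of an $e$-co-hook, except that we do not exchange the rows afterwards. Removing hooks for as long as possible gives the \emph{core} $\Lambda^\circ$. Let $\cR(\Lambda)$ be the multiset of positions at which hooks were removed. It is determined by the identity
\begin{equation}\label{eq:hooks}
\one_\Lambda-\one_{\Lambda^\circ}=\sum_{z\in\cR(\Lambda)}\big(\one_{\{z+v\}}-\one_{\{z\}}\big).
\end{equation}
The core is obtained by sliding the beads down in each coset of $\bbZ v$. Thus $\Lambda^\circ=\Theta^\circ$ if and only if $\Delta_f(\Lambda,\Theta)=0$ for all periodic $f$. In that case, with $\nabla f(z):=f(z+v)-f(z)$, we have for an arbitrary function $f$
\begin{equation}\label{eq:nabla}
\Delta_f(\Lambda,\Theta)=\sum_{z\in\cR(\Theta)}\nabla f(z)-\sum_{z\in\cR(\Lambda)}\nabla f(z).
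\end{equation}
Taking $f=\hg$ shows that two labels of $G_n$ with the same core have the same \emph{weight} $|\cR(\Lambda)|$.

\subsubsection{Families}\label{sssec:families}
Let $h_1\leq h_2\leq\cdots$ be the heights of the holes of $\Lambda$, and set $\Sigma_k(\Lambda):=h_1+\cdots+h_k$. For labels of the same group we write $\Lambda\lhd\Theta$ if $\Sigma_k(\Lambda)\leq\Sigma_k(\Theta)$ for all $k$, with strict inequality for some $k$. We write $\Lambda\unlhd\Theta$ if $\Lambda\lhd\Theta$ or $\Lambda=\Theta$.

\smallskip

This is the usual dominance order on the multisets of heights of the beads. Indeed, the inequalities $\Sigma_k(\Lambda)\leq\Sigma_k(\Theta)$ say that $\Delta_f(\Lambda,\Theta)\geq0$ for all the functions $f=\max(c-\hg,0)$ with $c\in\bbZ$. Dominance of the beads says the same for $f=\max(\hg-c,0)$, and the two conditions agree by \eqref{eq:rank}. In particular, if $\Lambda\unlhd\Theta$ then no bead of $\Lambda$ is higher than all the beads of $\Theta$.

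\subsubsection{The linkage order}
We order the positions by
$$z\leq z'\iff z'-z\in\bbN u+\bbN v.$$
Inside a row this is the order by height. For $z,z'$ in different rows it means that $\ell$ is unitary and $\hg(z')\geq\hg(z)+e$. For labels of the same group we write $\Lambda\preceq\Theta$ if $\Lambda^\circ=\Theta^\circ$ and there are numberings
\begin{equation}\label{eq:matching}
\cR(\Lambda)=\{z_1,\ldots,z_w\},\quad\cR(\Theta)=\{z'_1,\ldots,z'_w\}\quad\text{with $z_j\leq z'_j$ for all $j$.}
\end{equation}
We call $\preceq$ the \emph{linkage order}. Applying \eqref{eq:nabla} to $f=\max(\hg-c,0)$ shows that $\Lambda\preceq\Theta$ implies $\Lambda\unlhd\Theta$.

\begin{example}
Take $\mathrm{GU}_6(q)$ with $e=3$ and identify $P$ with $\bbZ$ by the height. The relation $z\leq z'$ on $P$ then means $z'-z\in\{0,2,3,4,\ldots\}$. The partition $321$ dominates four other partitions with empty $3$-core:
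$$\begin{array}{c|ccccc}
\lambda & 321 & 31^3 & 2^3 & 21^4 & 1^6\\\hline
\cR & \{0,-2\} & \{0,-3\} & \{-1,-2\} & \{-1,-4\} & \{-2,-5\}
\end{array}$$
Of these four, only $1^6$ lies below $321$ in the linkage order.
\end{example}

\subsection{Unipotent representations of finite classical groups}
We fix an $\ell$-modular system $(\bbK,\bbO,\Bbbk)$ with $\bbO$ complete. Each argument involves finitely many groups, and we take the system large enough for them. We write $\dec$ for the decomposition map.

\subsubsection{Unipotent characters}
Outside type $D$, the labels $\Lambda$ of $G_n$ parametrize its unipotent characters $[\Lambda]$, see \cite{Lu77} and \cite[\S13.8]{Ca85}. In types $A$ and ${}^2\!A$ the partition $(n)$ gives the trivial character.

\smallskip

In type $D$, an irreducible character of $G_n$ is called unipotent if it lies above a unipotent character of $\mathrm{SO}^\pm_{2n}(q)$. An unordered pair $\{\Lambda,\Lambda^\dag\}$ with $\Lambda\neq\Lambda^\dag$ labels one character of $\mathrm{SO}^\pm_{2n}(q)$, which has two extensions $[\Lambda]$ and $[\Lambda^\dag]$ to $G_n$. We say which is which in \S\ref{sssec:truncated}. For $n>0$, a label $\Lambda=\Lambda^\dag$ corresponds to two conjugate characters, and both induce to the same irreducible character $[\Lambda]$.

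\subsubsection{Unipotent $\ell$-blocks}
By \cite{FS82,FS89,CE94}, if $[\Lambda]$ and $[\Theta]$ lie in the same $\ell$-block then
\begin{equation}\label{eq:blocks}
\Theta^\circ=\Lambda^\circ,\quad\text{or the type is $D$ and }\Theta^\circ=(\Lambda^\dag)^\circ.
\end{equation}
The references use unordered symbols. In type $BC$ this causes no ambiguity. The defects of the two cores (the differences between the charges of their rows) are odd and congruent modulo $4$, because the labels have defect $1$ modulo $4$ and the same weight. Exchanging the rows would change this class.

\subsubsection{Decomposition matrix}
There are pairwise non-isomorphic simple $\Bbbk G_n$-modules $S_\Theta$, indexed by the labels, such that $\dec[\Lambda]=\sum_\Theta d_{\Lambda,\Theta}[S_\Theta]$ with
\begin{equation}\label{eq:unitri}
d_{\Lambda,\Lambda}=1\qquad\text{and}\qquad d_{\Lambda,\Theta}=0\ \text{ unless }\Lambda\unlhd\Theta.
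\end{equation}
See \cite{DJ89} for type $A$ and \cite{Ge91} for type ${}^2\!A$. For symplectic and special orthogonal groups this is \cite[Thm.~A]{BDT20}, in the form used in \cite[\S1.2]{DM20} and \cite[\S1.2.6]{DN21}. The partial order enters as follows. The projective characters of \cite{BDT20} are summands of generalized Gelfand--Graev characters, so they are triangular for the closure order on special unipotent classes \cite{AA07,Tay16}. That order is given by dominance of the multisets of entries of symbols \cite{Sp83,GI13}.

\smallskip

The statement passes from $\mathrm{SO}^\pm_{2n}(q)$ to $G_n=\mathrm{O}^\pm_{2n}(q)$ by Clifford theory. Unitriangularity determines the bijection $\chi\mapsto S_\chi$ for the subgroup, so this bijection commutes with conjugation by $G_n$. If $\chi$ is not $G_n$-stable, then $S_\chi$ induces to a simple module, which we attach to the induced character. If $\chi$ is stable, then $S_\chi$ has two extensions since $\ell$ is odd. Each extension of $\chi$ contains exactly one of them, with multiplicity one, and twisting by the determinant exchanges the two. In both cases the other composition factors lie above modules $S_\psi$ with $\psi$ strictly dominating $\chi$.

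\subsection{Branching rules}

\subsubsection{Lowering holes}
The group $G_{n+\delta m}$ has a split Levi subgroup $G_n\times\mathrm{GL}_m(q^\delta)$. For a $G_n$-module $V$ over $\bbK$, $\bbO$ or $\Bbbk$, let $R_mV$ be the Harish-Chandra induction of $V$ with $\mathrm{GL}_m(q^\delta)$ acting trivially. The functor $R_m$ is exact and commutes with $\dec$.

\smallskip

To \emph{lower} a hole is to move it from $z$ to $z-u$. An \emph{$m$-step} of $\Lambda$ is an abacus obtained by lowering $m$ distinct holes simultaneously, in such a way that all holes remain distinct. Each row of $\Lambda$ is the $\beta$-set of a partition, and lowering the $j$-th lowest hole of that row adds a box to the $j$-th column. An $m$-step thus adds horizontal strips of total size $m$. The comparison theorem of Howlett and Lehrer \cite{HL83} and the Pieri rule \cite[\S6.1]{GP00} give
\begin{equation}\label{eq:pieri}
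R_m[\Lambda]=\sum_{\Lambda'\text{ an $m$-step of }\Lambda}[\Lambda'].
\end{equation}
In type ${}^2\!A$ we use here the description of the Harish-Chandra series by $2$-cores and $2$-quotients \cite[Appendix]{FS90}.

\subsubsection{Truncated induction}\label{sssec:truncated}
The following refinement is needed only in Lemmas \ref{lem:cores} and \ref{lem:slide}. Suppose that the type is not $A$ and that $\ell\nmid q^\delta-1$, and put $F:=R_1$. Then $F$ has an endomorphism $X$, and $F^m$ carries an action of the affine Hecke algebra with parameter $q^\delta$, both defined over $\bbO$. The generators $T_1,\ldots,T_{m-1}$ are the Hecke operators of $\mathrm{GL}_m(q^\delta)$, and $X_j$ is $X$ acting on the $j$-th factor. If $\Lambda'$ is obtained from $\Lambda$ by lowering one hole to the position $z$, then $X$ acts by $q^z$ on the constituent $[\Lambda']$ of $F[\Lambda]$. This is due to Dudas, Varagnolo and Vasserot in types ${}^2\!A$ and $BC$, see \cite[\S4]{DVV19} and \cite[\S6]{DVV17}.

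\smallskip

The same construction applies in type $D$ (see \cite{LSZ23}), and we use it to fix the labeling. On $G_n$-modules, $X$ is $q^{-n}$ times the Hecke operator of a reflection exchanging the two isotropic lines of the added hyperbolic plane. Let $n=t^2$ and let $\gamma$ be a cuspidal unipotent character of $G_n$. The reflection is an involution and the unipotent radical has order $q^{2n}$, so the quadratic relation of \cite{HL80} on $F\gamma$ reads $X^2\in1+\bbK X$. The parameter of this Hecke algebra is $q^{2|t|}$ by \cite{Lu77}. Thus the eigenvalues of $X$ are $\pm\{q^t,-q^{-t}\}$, and twisting $\gamma$ by the determinant changes the sign. We give the charges $(t,-t)$ to the character with eigenvalues $q^t$ and $-q^{-t}$. We label its series through the Hecke algebras of type $B$, attaching $\lambda^1$ to $q^t$ and $\lambda^2$ to $-q^{-t}$. This lifts Lusztig's labeling. The $X_j$ are the Jucys--Murphy elements of these algebras, so they have the stated eigenvalues.

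\smallskip

The bimodule defining $R_m$ is the common $q^\delta$-eigenspace of the $T_j$ in the bimodule defining $F^m$. Symmetric polynomials in $X_1,\ldots,X_m$ commute with the $T_j$ and therefore act on it. As $\bbO$ is complete, this bimodule splits according to the reductions of their eigenvalues. For each multiset $\bi$ of $m$ residues we obtain a direct summand $R_\bi$ of $R_m$, which is exact and commutes with $\dec$. The character $R_\bi[\Lambda]$ is the part of \eqref{eq:pieri} in which the lowered holes arrive at positions with residues $\bi$.

\section{The strong linkage principle}

Throughout this section we assume that $d>1$.

\subsection{Induced composition factors}
We begin with the mechanism that carries a non-zero decomposition number to a larger group. It plays the role of the $i$-induction lemma of \cite[\S2.3]{DN21}. Working with simple modules and with the lowest holes frees us from any hypothesis on the crystal. By a \emph{set of $m$ lowest holes} of $\Theta$ we mean a set of $m$ holes whose heights add up to $\Sigma_m(\Theta)$. Lowering such a set is always an $m$-step.

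\begin{lemma}\label{lem:up}
Suppose that $d_{\Lambda,\Theta}\neq0$, and let $\Theta'$ be obtained by lowering a set of $m$ lowest holes of $\Theta$. Then $d_{\Lambda',\Theta'}\neq0$ for some $m$-step $\Lambda'$ of $\Lambda$. In the situation of \S\ref{sssec:truncated}, one can choose $\Lambda'$ so that the holes lowered in $\Lambda$ and in $\Theta$ have the same multiset of residues.
\end{lemma}

\begin{proof}
If $\Xi'$ is an $m$-step of a label $\Xi$, then
$$\Sigma_k(\Xi')\geq\Sigma_k(\Xi)-\delta\min(k,m)\quad\text{for all }k,$$
and equality holds throughout for the step from $\Theta$ to $\Theta'$. Suppose that $\Theta\unlhd\Xi$. Then $\Sigma_k(\Xi')\geq\Sigma_k(\Theta')$ for all $k$, with a strict inequality if $\Xi\neq\Theta$. By \eqref{eq:unitri} we get $d_{\Xi',\Theta'}=0$ unless $\Xi=\Theta$ and $\Xi'=\Theta'$.

\smallskip

Inverting \eqref{eq:unitri} gives $[S_\Theta]=\sum_{\Theta\unlhd\Xi}c_\Xi\,\dec[\Xi]$ with $c_\Xi\in\bbZ$ and $c_\Theta=1$. By \eqref{eq:pieri}, the multiplicity of $S_{\Theta'}$ in $R_mS_\Theta$ is therefore
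$$\sum_{\Theta\unlhd\Xi}c_\Xi\sum_{\Xi'}d_{\Xi',\Theta'}=1.$$
Since $R_m$ is exact and $S_\Theta$ occurs in $\dec[\Lambda]$, the module $S_{\Theta'}$ occurs in $\dec(R_m[\Lambda])$, hence in $\dec[\Lambda']$ for some $m$-step $\Lambda'$. For the last assertion, run the same argument with the summand $R_\bi$ for which $[\Theta']$ occurs in $R_\bi[\Theta]$.
\end{proof}

A first application removes the ambiguity in \eqref{eq:blocks}.

\begin{lemma}\label{lem:cores}
If $d_{\Lambda,\Theta}\neq0$ then $\Lambda^\circ=\Theta^\circ$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{eq:blocks} the type is $D$, and \S\ref{sssec:truncated} applies since $d>1$. Lemma~\ref{lem:up} with $m=1$ gives $\Lambda',\Theta'$ with $d_{\Lambda',\Theta'}\neq0$, where both lowered holes arrive in the same coset $z+\bbZ v$. For periodic $f$ we have $\Delta_f(\Lambda',\Theta')=\Delta_f(\Lambda,\Theta)$, so the cores of $\Lambda'$ and $\Theta'$ also differ. Now \eqref{eq:blocks} gives $\Delta_f(\Lambda^\dag,\Theta)=\Delta_f(\Lambda'^\dag,\Theta')=0$. Subtracting, and writing $\iota=(0,1)$, we find
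$$f(z+u)-f(z)=f(z+u+\iota)-f(z+\iota).$$
Take for $f$ the characteristic function of $z+u+\bbZ v$. The left side is $1$ because $u\notin\bbZ v$. The right side is at most $0$ because $\iota\notin\bbZ v$. This is a contradiction.
\end{proof}

At linear primes one can also move one row while keeping the other fixed.

\begin{lemma}\label{lem:slide}
Suppose that $\ell$ is linear and that the type is not $A$. Fix a row $P_\epsilon$ and assume that $d_{\Lambda,\Theta}\neq0$. Then there are labels $\Lambda^+,\Theta^+$ with $d_{\Lambda^+,\Theta^+}\neq0$, which agree with $\Lambda,\Theta$ respectively on the other row, and which satisfy
$$(\one_{\Theta^+}-\one_{\Lambda^+})(z-u)=(\one_\Theta-\one_\Lambda)(z)\quad\text{for all }z\in P_\epsilon.$$
\end{lemma}

\begin{proof}
Since $\ell$ is linear and $d>1$ we have $\ell\nmid q^\delta-1$, and the two rows have no residue in common. Let $R^\epsilon_m$ be the sum of the functors $R_\bi$ for which $\bi$ consists of residues of $P_\epsilon$. It selects the $m$-steps that take place in $P_\epsilon$.

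\smallskip

Let $\cB$ be the set of labels of our group with core $\Theta^\circ$. For $\Xi\in\cB$, the row $\Xi\cap P_\epsilon$ is the $\beta$-set of a partition $\xi$, with a charge independent of $\Xi$. Let $\Xi^+$ be obtained by lowering the $m$ lowest holes of that row. We take $m$ large. Then $\xi$ is replaced by $(m,\xi_1,\xi_2,\ldots)$, and the highest bead of $\Xi^+$ lies in $P_\epsilon$ and does not depend on $\Xi$. The holes in $P_\epsilon$ that were not lowered do not depend on $\Xi$ either, which gives the displayed identity. Any other $m$-step $\Xi'$ in $P_\epsilon$ produces a first part larger than $m$, hence a higher bead. By \S\ref{sssec:families} and \eqref{eq:unitri} it satisfies $d_{\Xi',\Omega^+}=0$ for all $\Omega\in\cB$.

\smallskip

Consider the matrices, indexed by $\cB\times\cB$ and with entries in $\bbN$,
$$\mathbf{D}=(d_{\Xi,\Omega}),\qquad\mathbf{D}^+=(d_{\Xi^+,\Omega^+}),\qquad\mathbf{C}=\big([R^\epsilon_mS_\Xi:S_{\Omega^+}]\big).$$
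Computing the multiplicity of $S_{\Omega^+}$ in $\dec(R_m^\epsilon[\Xi])$ in two ways gives $\mathbf{D}^+=\mathbf{D}\mathbf{C}$, by Lemma~\ref{lem:cores} and the previous paragraph. Each of $\mathbf{D}$ and $\mathbf{D}^+$ is unitriangular for some ordering of $\cB$. Hence $\det\mathbf{C}=1$ and $\mathbf{C}\leq\mathbf{D}^+$ entrywise. So $\mathbf{C}$ is triangular for the ordering of $\mathbf{D}^+$, and its diagonal entries equal $1$. It follows that $\mathbf{D}^+\geq\mathbf{D}$ entrywise.
\end{proof}

\subsection{Counting hook positions}
We now combine induction with unitriangularity in the larger group. For a real-valued function $r$ we write $r_+=\max(r,0)$ and $r_-=\max(-r,0)$.

\begin{prop}\label{prop:key}
Suppose that $d_{\Lambda,\Theta}\neq0$. Let $r:P\to\bbZ$ and $c\in\bbZ$ be such that
\begin{itemize}
\item[(i)] $r(z+u)\geq r(z)$ and $r(z+v)=r(z)+1$ for all $z$;
\item[(ii)] $r(z)\leq0$ if $\hg(z)\leq c$, and $r(z)\geq0$ if $\hg(z)>c$;
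\item[(iii)] the maximum $\eta_0$ on $P$ of the periodic function $\eta:=r-\hg/e$ is attained in every row that contains a hole of $\Theta$ of height at most $c$.
\end{itemize}
Then $\Delta_{r_+}(\Lambda,\Theta)\geq0$.
\end{prop}

\begin{proof}
\textbf{Step 1.} Let $y_1,\ldots,y_m$ be the holes of $\Theta$ of height at most $c$, listed by non-decreasing height. As $P/\bbZ v$ is finite, $\eta(y_j-ku)$ is a periodic function of $k\in\bbZ$. By (iii) we can choose integers $k_1\geq\cdots\geq k_m\geq0$ such that $y_j^*:=y_j-k_ju$ satisfies $\eta(y_j^*)=\eta_0$ for all $j$. Let $\Theta^*$ be obtained from $\Theta$ by moving each $y_j$ to $y_j^*$.

\smallskip

We reach $\Theta^*$ by lowering all $m$ holes $k_m$ times, then the first $m-1$ of them $k_{m-1}-k_m$ times, and so on. Each time we lower a set of lowest holes. Lemma~\ref{lem:up} therefore provides a label $\Lambda^*$, obtained from $\Lambda$ by successively lowering holes, such that $d_{\Lambda^*,\Theta^*}\neq0$.

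\smallskip

\noindent\textbf{Step 2.} By (i), lowering a hole does not increase the value of $r_+$ on it, so $\Delta_{r_+}(\Lambda,\Lambda^*)\geq0$. By (ii), $r_+$ vanishes at every $y_j$ and $y_j^*$, so $\Delta_{r_+}(\Theta^*,\Theta)=0$. Hence
$$\Delta_{r_+}(\Lambda,\Theta)\geq\Delta_{r_+}(\Lambda^*,\Theta^*).$$
We have $\Delta_\eta(\Lambda^*,\Theta^*)=0$ by Lemma~\ref{lem:cores} and $\Delta_\hg(\Lambda^*,\Theta^*)=0$ by \eqref{eq:rank}. Thus $\Delta_r(\Lambda^*,\Theta^*)=0$. Since $r_+=r+r_-$, it is enough to prove that $\Delta_{r_-}(\Lambda^*,\Theta^*)\geq0$.

\smallskip

\noindent\textbf{Step 3.} By (ii), $r_-$ vanishes on all but finitely many holes of any abacus, and
$$\sum_{z\notin\Theta^*}r_-(z)=-\sum_{j=1}^mr(y_j^*)=-\frac{\Sigma_m(\Theta^*)}{e}-m\eta_0.$$
If $Y$ is a set of $m$ lowest holes of $\Lambda^*$, then
$$\sum_{z\notin\Lambda^*}r_-(z)\geq-\sum_{z\in Y}r(z)\geq-\frac{\Sigma_m(\Lambda^*)}{e}-m\eta_0.$$
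Therefore $e\,\Delta_{r_-}(\Lambda^*,\Theta^*)\geq\Sigma_m(\Theta^*)-\Sigma_m(\Lambda^*)$. The right side is non-negative by \eqref{eq:unitri} for the larger group.
\end{proof}

\begin{theorem}\label{thm:linkage}
Assume that $d>1$. If $\Lambda,\Theta$ are labels of $G_n$ with $d_{\Lambda,\Theta}\neq0$, then $\Lambda\preceq\Theta$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:cores} the two labels have the same core, hence the same weight. Let $Z$ be a non-empty finite set of positions and put $U:=Z+\bbN u+\bbN v$. We claim that, counting with multiplicities,
\begin{equation}\label{eq:hall}
|\cR(\Lambda)\cap U|\leq|\cR(\Theta)\cap U|.
\end{equation}
Applied to the subsets $Z$ of $\cR(\Lambda)$, this is the condition in Hall's marriage theorem for a matching \eqref{eq:matching} to exist. By \eqref{eq:nabla}, the claim amounts to $\Delta_f(\Lambda,\Theta)\geq0$ for some function $f$ with $\nabla f=\one_U$.

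\smallskip

\noindent\textbf{Step 1.} Suppose that $\ell$ is unitary or that the type is $A$. For any positions $z,z'$, one of $z'$ and $z'+v$ lies in the row of $z$. Hence
\begin{equation}\label{eq:tworows}
\hg(z)\leq\hg(z')\ \Longrightarrow\ z\leq z'+v.
\end{equation}
It follows that $U$ contains all positions of large height, and its heights are clearly bounded below. We may thus define $r(z):=\max\{j\in\bbZ\mid z-jv\in U\}$. This function is order preserving and satisfies (i) of Proposition~\ref{prop:key}. Moreover $U=\{z\mid r(z)\geq0\}$, so that $\nabla r_+=\one_U$.

\smallskip

Let $z_0$ be a position of maximal height outside $U$, and let $c:=\hg(z_0)$. If $\hg(z)>c$ then $r(z)\geq0$. If $\hg(z)\leq c$ then $r(z)\leq r(z_0)+1\leq0$ by \eqref{eq:tworows}. This is (ii). Condition (iii) holds because every non-empty row meets every coset of $\bbZ v$. Proposition~\ref{prop:key} now gives \eqref{eq:hall}.

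\smallskip

\noindent\textbf{Step 2.} Suppose that $\ell$ is linear and that there are two rows. Let $z_0\in P_\epsilon$. We first prove \eqref{eq:hall} for the set $U':=(z_0+\bbN u)\cup P_{1-\epsilon}$. Choose $k\geq0$ such that $c:=\hg(z_0-ku)$ is smaller than the height of every hole of $\Lambda$ or $\Theta$ in $P_{1-\epsilon}$. Apply Lemma~\ref{lem:slide} $k$ times to obtain labels $\Lambda^{(k)},\Theta^{(k)}$. The function $r:=\lfloor(\hg-c)/e\rfloor$ satisfies (i) and (ii). It satisfies (iii) for $\Theta^{(k)}$, since $\eta$ is maximal at $z_0-ku\in P_\epsilon$. Therefore
$$0\leq\Delta_{r_+}(\Lambda^{(k)},\Theta^{(k)})=\Delta_f(\Lambda,\Theta),\quad\text{where }f(z):=\begin{cases}r_+(z-ku)&\text{if }z\in P_\epsilon,\\ r(z)&\text{if }z\in P_{1-\epsilon}.\end{cases}$$
Here we used that $r=r_+$ at the positions of $P_{1-\epsilon}$ where $\Lambda$ and $\Theta$ differ. As $\nabla f=\one_{U'}$, we get \eqref{eq:hall} for $U'$. Taking $z_0$ of large height, we also get it for $P_{1-\epsilon}$.

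\smallskip

Each of $U\cup P_0$ and $U\cup P_1$ has one of these two forms. Since $\one_U=\one_{U\cup P_0}+\one_{U\cup P_1}-1$ and the weights are equal, \eqref{eq:hall} follows for $U$.
\end{proof}

\subsection{Entries between different Harish-Chandra series}
At unitary primes a decomposition number can link two different ordinary Harish-Chandra series. Theorem~\ref{thm:linkage} shows that such entries lie far from the diagonal. Let $a_\Lambda$ and $A_\Lambda$ be the valuation and the degree of the generic degree of $[\Lambda]$.

\begin{corollary}
Suppose that the type is $BC$ or $D$ and that $\ell$ is unitary. If $d_{\Lambda,\Theta}\neq0$ then
$$(a_\Lambda+A_\Lambda)-(a_\Theta+A_\Theta)\geq e^2\,|t(\Lambda)-t(\Theta)|.$$
\end{corollary}

\begin{proof}
By the degree formula \eqref{eq:beaddegree} and by \eqref{eq:rank}, the left side is $\Delta_{\hg^2}(\Lambda,\Theta)$. With the notation of \eqref{eq:matching} this equals $2e\sum_j(\hg(z_j')-\hg(z_j))$. Removing a hook raises or lowers the charge of the row $P_0$ by one, according to the row of the hook. So at least $|t(\Lambda)-t(\Theta)|/2$ of the pairs $(z_j,z_j')$ lie in different rows, and each of them contributes at least $2e^2$.
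\end{proof}

\begin{example}\label{ex:DN}
Consider the principal block of $\mathrm{Sp}_{4e}(q)$ for $d=2e\geq6$, with the notation of \cite{DN21} for its characters. Let
$$\mathcal{A}=\{(-j,0)\mid0\leq j\leq e\}\cup\{(-i,1)\mid0<i<e\}.$$
The multisets $\cR$ in this block are the pairs of distinct elements of $\mathcal{A}$ and the pairs $\{y,y\pm v\}$ with $y\in\mathcal{A}$. The four cuspidal simple modules have the following labels.
$$\begin{array}{c|c|c}
[\Theta] & \cR(\Theta) & [\Lambda]\text{ with }\Lambda\prec\Theta\\\hline
{[.1^{2e}]} & \{(-e,0),(-2e,1)\} & \text{none}\\
{[1^{2e}.]} & \{(1-e,1),(1-2e,0)\} & \text{none}\\
{[2^{e-1}.]_{B_2}} & \{(1-e,0),(-e,0)\} & [.1^{2e}]\\
{[.2^{e-3}]_{B_6}} & \{(2-e,1),(1-e,1)\} & [1^{2e}.]
\end{array}$$
We recover exactly the vanishing results of \cite[\S2.3]{DN21}. In the last line the order on families leaves eleven candidates. In the second line, neither that order nor Craven's function excludes the Steinberg character $[.1^{2e}]$, since $\pi_{1/d}$ equals $4e$ on it and $4e-1$ on $[1^{2e}.]$.
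\end{example}

\begin{remark}
As for algebraic groups, the converse of Theorem~\ref{thm:linkage} is false. For $\mathrm{GU}_3(q)$ with $\ell\mid q+1$ we have $21\prec3$, but the reduction of the cuspidal character $[21]$ has no trivial composition factor.
\end{remark}

\section{Craven's conjecture}

In this section $d\geq1$ is arbitrary. We fix an integer $\kappa\geq1$ prime to $d$ and set $\alpha:=\kappa/d$.

\subsection{The perversity function}
Let $\bq$ be an indeterminate, and let $\mathcal{F}$ be the multiplicative group generated by $\mathbb{Q}^\times$, $\bq$ and the cyclotomic polynomials. For a polynomial $f\in\mathcal{F}$, let $a(f)$ be its valuation, $A(f)$ its degree and $m_f(\zeta)$ the multiplicity of $\zeta$ as a root. Following \cite{Cr12} we set
$$\pi_\alpha(f):=\alpha\big(a(f)+A(f)\big)+\frac{m_f(1)}{2}+\sum_{0<y\leq\alpha}m_f\big(\exp(2\pi\sqrt{-1}\,y)\big).$$
This extends to a homomorphism $\mathcal{F}\to\mathbb{Q}$. For a unipotent character $\chi$ with generic degree $\Deg(\chi)$ we put $\pi_\alpha(\chi):=\pi_\alpha(\Deg(\chi))$. Craven subtracts a constant depending only on the block, which plays no role here.

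\smallskip

For $y\in\bbR$ let $\md(y):=(\lfloor y\rfloor+\lceil y\rceil)/2$. This function is odd and non-decreasing, it is positive for $y>0$, and $\md(y+1)=\md(y)+1$. We can therefore define an odd function $\rho$ on $P$ by
$$\rho(x,\epsilon):=\md\Big(\alpha x+\frac{\epsilon}{2}\Big)-\frac{\epsilon}{2}.$$
Write $v=(e,\epsilon)$. If $\epsilon=0$ then $d$ divides $e$. If $\epsilon=1$ then $d$ is even, $e\equiv d/2$ modulo $d$, and $\kappa$ is odd. In both cases $\alpha e+\epsilon/2\in\bbZ$. Hence
\begin{equation}\label{eq:rho}
\rho(z+v)=\rho(z)+\alpha e,\qquad\rho(z+u)\geq\rho(z),\qquad\rho(u)>0.
\end{equation}
In particular $\rho$ is order preserving, and $\rho(z)>0$ whenever $z>0$.

\smallskip

Fix $b$ such that every label of $G_n$ contains all positions of height less than $-b$ and none of height greater than $b$. Let $H_\Lambda$ be the finite set of holes of $\Lambda$ of height at most $b$, and set
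$$\cE(\Lambda):=\frac12\sum_{y,z\in H_\Lambda}|\rho(z-y)|.$$
The following formula is a computation with generic degrees, which we carry out in the appendix.

\begin{prop}\label{prop:energy}
If $\Lambda,\Theta$ are labels of $G_n$ with the same core, then
$$\pi_\alpha([\Lambda])-\pi_\alpha([\Theta])=\cE(\Lambda)-\cE(\Theta).$$
\end{prop}

\subsection{Unitriangularity}
It remains to compare $\cE$ with the linkage order.

\begin{lemma}\label{lem:monotone}
If $\Lambda\preceq\Theta$ and $\Lambda\neq\Theta$, then $\cE(\Lambda)>\cE(\Theta)$.
\end{lemma}

\begin{proof}
For $y\in P$ let $f_y(z):=|\rho(z-y)|$. We have $f_y(z)=f_z(y)$ and $\one_{H_\Lambda}-\one_{H_\Theta}=\one_\Theta-\one_\Lambda$. Factoring the difference of two values of a quadratic form, we get
\begin{equation}\label{eq:polar}
\cE(\Lambda)-\cE(\Theta)=\frac12\sum_{y\in P}\big(\one_{H_\Lambda}(y)+\one_{H_\Theta}(y)\big)\,\Delta_{f_y}(\Lambda,\Theta).
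\end{equation}
Put $\omega:=\alpha e$ and $g(s):=|s+\omega|-|s|$. The function $g$ is non-decreasing on $\bbR$ and strictly increasing on $[-\omega,0]$. By \eqref{eq:rho} we have $\nabla f_y(z)=g(\rho(z-y))$. With the notation of \eqref{eq:matching}, equation \eqref{eq:nabla} gives
$$\Delta_{f_y}(\Lambda,\Theta)=\sum_{j=1}^w\Big(g\big(\rho(z_j'-y)\big)-g\big(\rho(z_j-y)\big)\Big).$$
Every term of this sum is non-negative. So it suffices to find one $y\in H_\Theta$ for which some term is positive.

\smallskip

By \eqref{eq:rank} there is a position $y\in\Lambda\smallsetminus\Theta$, and it lies in $H_\Theta$. By \eqref{eq:hooks},
$$\one_\Theta-\one_\Lambda=\sum_{j:\,z_j\neq z_j'}\big(\one_{\{z_j'+v\}}-\one_{\{z_j'\}}-\one_{\{z_j+v\}}+\one_{\{z_j\}}\big).$$
The left side is negative at $y$. Hence there is an index $j$ with $z_j<z_j'$ such that $y=z_j'$ or $y=z_j+v$. Let $s:=\rho(z_j'-z_j)>0$. The $j$-th term is $g(0)-g(-s)$ in the first case and $g(s-\omega)-g(-\omega)$ in the second. Both are positive.
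\end{proof}

\begin{theorem}\label{thm:craven}
Let $G$ be one of the groups $G_n$, or $\mathrm{SO}^\pm_{2n}(q)$ with $q$ odd. If $\chi\neq\psi$ are unipotent characters of $G$ with $d_{\chi,\psi}\neq0$, then $\pi_\alpha(\chi)>\pi_\alpha(\psi)$.
\end{theorem}

\begin{proof}
First let $G=G_n$, $\chi=[\Lambda]$ and $\psi=[\Theta]$. If $d>1$, the result follows from Theorem~\ref{thm:linkage}, Proposition~\ref{prop:energy} and Lemma~\ref{lem:monotone}.

\smallskip

If $d=1$, the relation $\Lambda\lhd\Theta$ given by \eqref{eq:unitri} is enough. Exchanging the rows of $\Lambda$ in type $D$ changes neither its degree nor the $\Sigma_k$, so by \eqref{eq:blocks} we may assume that the cores agree. Now $\rho=\kappa\hg$, and with $N=|H_\Lambda|=|H_\Theta|$ we have
$$\cE(\Lambda)=\kappa\Big((N-1)\Sigma_N(\Lambda)-2\sum_{k<N}\Sigma_k(\Lambda)\Big).$$
Since $\Sigma_k(\Lambda)=\Sigma_k(\Theta)$ for $k\geq N$, we obtain $\cE(\Lambda)>\cE(\Theta)$.

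\smallskip

Finally let $G=\mathrm{SO}^\pm_{2n}(q)$, and let $[\Lambda]$ be a character of $\mathrm{O}^\pm_{2n}(q)$ above $\chi$. Some composition factor of $\dec[\Lambda]$ lies above $S_\psi$, and it is $S_\Theta$ for a character $[\Theta]$ above $\psi$. By unitriangularity for $G$ we have $\Lambda\lhd\Theta$, so $\Lambda\neq\Theta$. Passing from $\chi,\psi$ to $[\Lambda],[\Theta]$ multiplies each generic degree by $1$ or $2$, which does not affect $\pi_\alpha$. We conclude by the first part of the proof.
\end{proof}

\appendix
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{subsection}{0}

\section*{Appendix: Computation of the perversity function}

We prove Proposition~\ref{prop:energy}. Let $W$ be the set of positions with height in $[-b,b]$. It is the disjoint union of $B_\Lambda:=\Lambda\cap W$ and $H_\Lambda$. By \eqref{eq:rank}, the cardinality and the sum of the heights of each of these two sets do not depend on the label $\Lambda$.

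\subsection{Generic degrees in terms of holes}
For $z=(x,\epsilon)$ put $\bq^z:=(-1)^\epsilon\bq^x$. For $Z\subset W$ let $V(Z)$ be the product of the factors $\bq^z-\bq^{z'}$ over the two-element subsets $\{z,z'\}$ of $Z$, defined up to sign. Let $p\in P$ be $(1,0)$ in type $A$, $(1,1)$ in type ${}^2\!A$, and $(2,0)$ in types $BC$ and $D$. Set $\bp:=\bq^p$, and note that $ep\in\bbZ v$ in all cases.

\smallskip

We write $\doteq$ for equality up to a non-zero rational number and an element of $\mathcal{F}$ independent of $\Lambda$. The degree formulas in \cite[\S13.8]{Ca85}, applied to the finite $\beta$-set or symbol with entries $\hg(z)+b$ for $z\in B_\Lambda$, take the uniform shape
\begin{equation}\label{eq:beaddegree}
\Deg([\Lambda])\doteq V(B_\Lambda)\prod_{z\in B_\Lambda}\prod_{k=1}^{\hg(z)+b}(\bp^k-1)^{-1}.
\end{equation}

\begin{lemma}\label{lem:holedegree}
Let $\phi_j:=\prod_{k=1}^j(1-\bp^{-k})$. Then
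$$\Deg([\Lambda])\doteq V(H_\Lambda)\prod_{z\in H_\Lambda}\phi_{b-\hg(z)}^{-1}.$$
\end{lemma}

\begin{proof}
For $z\in W$ let $\Pi(z):=\prod_{z'\in W\smallsetminus\{z\}}(\bq^z-\bq^{z'})$. Sorting the pairs in $W$ by the number of beads they contain gives
$$V(B_\Lambda)V(W)=\pm V(H_\Lambda)\prod_{z\in B_\Lambda}\Pi(z).$$
Let $x=\hg(z)$. The positions of a given height $y\neq x$ contribute $\bp^x-\bp^y=\bp^y(\bp^{x-y}-1)$ to $\Pi(z)$. In types $BC$ and $D$ the other position of height $x$ contributes $\pm2\bq^x$. Since the sum of the heights in $B_\Lambda$ does not depend on $\Lambda$, the monomial factors can be discarded, and
$$\prod_{z\in B_\Lambda}\Pi(z)\doteq\prod_{z\in B_\Lambda}\Big(\phi_{b-\hg(z)}\prod_{k=1}^{\hg(z)+b}(\bp^k-1)\Big).$$
Thus $\Deg([\Lambda])\doteq V(H_\Lambda)\prod_{z\in B_\Lambda}\phi_{b-\hg(z)}$. Dividing by $\prod_{z\in W}\phi_{b-\hg(z)}$ gives the lemma.
\end{proof}

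\subsection{Proof of Proposition \ref{prop:energy}}
For $k\geq1$, counting roots gives
$$\pi_\alpha(\bq)=2\alpha,\quad\pi_\alpha(\bq^k-1)=\alpha k+\lfloor\alpha k\rfloor+\tfrac12,\quad\pi_\alpha(\bq^k+1)=\alpha k+\lfloor\alpha k+\tfrac12\rfloor.$$
The last formula also holds for $k=0$. Let $\tau(x,\epsilon)$ be $1/2$ if $\alpha x+\epsilon/2\in\bbZ$, and $0$ otherwise. The function $\tau$ is even and periodic, while $\rho$ is odd and is non-negative on positions of non-negative height. The three formulas therefore combine into
\begin{equation}\label{eq:pifactor}
\pi_\alpha(\bq^z-\bq^{z'})=\alpha\hg(z)+\alpha\hg(z')+|\rho(z-z')|+\tau(z-z')\qquad(z\neq z').
\end{equation}

Let $\Lambda$ run over the labels of $G_n$ with a given core. Then the number of elements of $H_\Lambda$ in each coset of $\bbZ v$ is constant, and so is the sum of their heights. Summing \eqref{eq:pifactor} over the pairs in $H_\Lambda$, we find that $\pi_\alpha(V(H_\Lambda))-\cE(\Lambda)$ is constant.

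\smallskip

For the other factors in Lemma~\ref{lem:holedegree}, equation \eqref{eq:pifactor} gives
$$\pi_\alpha(1-\bp^{-k})=(\rho-\alpha\hg+\tau)(kp)\qquad(k\geq1).$$
The function $\rho-\alpha\hg+\tau$ is periodic by \eqref{eq:rho}, and $ep\in\bbZ v$. So this number depends only on $k$ modulo $e$. It follows that $z\mapsto\pi_\alpha(\phi_{b-\hg(z)})$ is the restriction to $W$ of the sum of a multiple of $\hg$ and a periodic function. Its sum over $H_\Lambda$ is therefore constant. By Lemma~\ref{lem:holedegree}, $\pi_\alpha([\Lambda])-\cE(\Lambda)$ is constant, as claimed.\qed

\end{document}
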